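\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\L{{\mathcal L}}
\def\U{{\mathcal U}}
\def\br{{\bf r}}
\def\e{\varepsilon}
\def\om{\omega}

\begin{document}
\title[Multifractal formalism for self-affine measures]{Multifractal formalism for self-affine measures in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a Gibbs measure, for instance a self-affine measure, on a self-affine set in $\R^d$. Assume the strong open set condition, and assume that the linear parts are dominated and act irreducibly on every exterior power. We compute the $L^q$-spectrum of $\mu$ for $0\le q\le 1$ by a finite cascade of pressure equations. We prove the multifractal formalism at all the corresponding exponents, that is, from the dimension of $\mu$ to the top of the spectrum. No set of parameters is excluded. The main step is a projection theorem: if $\dim\mu>k$, then every projection of $\mu$ onto a $k$-plane is absolutely continuous, and any two Gibbs measures of dimension greater than $k$ have equivalent projections.
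\end{abstract}
\maketitle

\section{Introduction}

Multifractal analysis describes a compactly supported probability measure $\mu$ on $\R^d$ through the level sets
$$
E_\mu(\alpha)=\Big\{z:\ \lim_{r\to0}\frac{\log\mu(B(z,r))}{\log r}=\alpha\Big\}.
$$
The multifractal formalism predicts that $\dim_HE_\mu(\alpha)$ is the Legendre transform of the $L^q$-spectrum. For $q\ge0$ the latter is
\begin{equation}\label{Lq}
\tau_\mu(q)=\liminf_{r\to0}\frac{\log\sum_Q\mu(Q)^q}{\log r},
\end{equation}
where $Q$ runs over the cubes of positive mass in the grid of side $r$. For Gibbs measures on conformal repellers, the prediction follows from the classical thermodynamic formalism \cite{PW}. In the non-conformal case, the dimensions of the level sets are known for Sierpinski carpets and, under a separation condition, for sponges \cite{Kin,Ols,BM,JR}. The weighted thermodynamic formalism of Barral and Feng \cite{BF09} expresses them through a weighted pressure. That theory needs a chain of factor maps, which the coordinate projections provide. A typical tuple of matrices has no invariant subspace, and then there is no such chain.

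For general linear parts, Falconer \cite{Fal99} computed $\tau_\mu(q)$ for $1<q\le2$ and almost all translations. He asked for the spectrum outside this range and for the multifractal structure. Barral and Feng \cite{BF13} gave a partial answer, again for almost all translations. For $0<q<1$ their main theorem covers the range where the $L^q$-dimension is less than one. They also showed that Falconer's expression cannot be correct on all of $(0,1)$, because it need not be concave. In this paper we settle the range $0\le q\le1$, in every dimension, for all systems satisfying three explicit conditions.

We first fix the setting. Let $d\ge 2$, and let $\{f_i\}_{i\in\A}$, $2\le\#\A<\infty$, be invertible affine maps of $\R^d$ whose linear parts satisfy $\|A_i\|<1$. Let $K$ be the attractor, $\Sigma=\A^\N$, and $\Pi:\Sigma\to K$ the coding map. For a word $u=u_1\ldots u_n$, write $f_u=f_{u_1}\circ\cdots\circ f_{u_n}$ and $A_u=A_{u_1}\cdots A_{u_n}$. Let $s_1(u)\ge\dots\ge s_d(u)$ be the singular values of $A_u$. We assume the following throughout.
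\begin{itemize}
\item[(H1)] \emph{Domination.} There are $C,c>0$ such that $s_{k+1}(u)\le Ce^{-c|u|}s_k(u)$ for all words $u$ and $1\le k<d$.
\item[(H2)] \emph{Irreducibility.} For $1\le k<d$, the maps $\wedge^kA_i$ have no common invariant subspace other than $\{0\}$ and $\wedge^k\R^d$.
\item[(H3)] \emph{Strong open set condition.} There is an open set $U$ meeting $K$ such that the sets $f_i(U)$ are disjoint subsets of $U$.
\end{itemize}
Domination and strong separation are open conditions, and (H2) holds on an open dense set of tuples (see \cite{BKK}). So (H1)--(H3) hold, for example, on an open dense subset of a neighbourhood of any strongly separated Sierpinski sponge with distinct contraction ratios.

A \emph{Gibbs measure} is the equilibrium state on $\Sigma$ of a H\"older potential. We use the same letter for its image under $\Pi$. Self-affine measures with positive weights are examples. Fix a Gibbs measure $\mu$ and put
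$$
P(q;t_1,\dots,t_d)=\lim_{n\to\infty}\frac1n\log\sum_{u\in\A^n}\mu[u]^q\,s_1(u)^{t_1}\cdots s_d(u)^{t_d}.
$$
By (H1) this function is real analytic, convex, and strictly decreasing in each $t_i$.

We now define a function $\tau$ on $[0,1]$. Set $q_0=1$. Suppose that $q_j$ and $\beta_1,\dots,\beta_j$ have been defined. Define $T_j(q)$ and $F_j(q)$ by
\begin{equation}\label{Tj}
P\big(q;\,1-\beta_1q,\dots,1-\beta_jq,\,-T_j(q),\,0,\dots,0\big)=0,\qquad F_j(q)=qT_j'(q)-T_j(q).
\end{equation}
If $F_j(0)\le1$, put $m=j$ and $q_{m+1}=0$, and stop. Otherwise put
$$
q_{j+1}=\sup\{q\in[0,q_j]:\ F_j(q)>1\},\qquad \beta_{j+1}=\frac{1+T_j(q_{j+1})}{q_{j+1}},
$$
and continue. The procedure stops with $m\le d-1$ (Lemma \ref{lem-tau}). Finally let
\begin{equation}\label{tau}
\tau(q)=\sum_{i=1}^j(\beta_iq-1)+T_j(q)\qquad\text{for }q_{j+1}\le q\le q_j,\quad 0\le j\le m.
\end{equation}
Our main result is the following.

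\begin{thm}\label{thm-1}
Assume {\rm(H1)--(H3)}, and let $\mu$ be a Gibbs measure.
\begin{itemize}
\item[(i)] For $q\in[0,1]$, the lower limit in \eqref{Lq} is a limit, and $\tau_\mu(q)=\tau(q)$. This function is $C^1$ and piecewise analytic on $[0,1]$, with $\tau'(1)=\dim\mu$ and $-\tau(0)=\dim_HK$.
\item[(ii)] For every $\alpha\in[\tau'(1),\tau'(0)]$,
$$
\dim_HE_\mu(\alpha)=\min_{0\le q\le1}\{\alpha q-\tau(q)\},
$$
and $E_\mu(\alpha)$ carries a Gibbs measure of this dimension.
\end{itemize}
\end{thm}

The difficulty is as follows. Suppose that $E_\mu(\alpha)$ has dimension between $k$ and $k+1$. A small ball around a typical point of this set pulls back to a thin neighbourhood of a $(d-k)$-plane. The $\mu$-mass of this neighbourhood comes from cylinders whose statistics differ from those of the point itself. One must therefore compare the $k$-dimensional projections of \emph{different} Gibbs measures. Knowing that these projections have dimension $k$ is not enough, since they could still be mutually singular. The next theorem excludes this. We write $\pi_V$ for the orthogonal projection onto $V$, and $\L^k$ for Lebesgue measure.

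\begin{thm}\label{thm-2}
Assume {\rm(H1)--(H3)}. Let $1\le k<d$, and let $\nu,\nu'$ be Gibbs measures of dimension greater than $k$. There are $C,\kappa>0$ and $p>1$ such that the following holds for every $k$-dimensional subspace $V$ of $\R^d$.
\begin{itemize}
\item[(i)] The measure $\pi_V\nu$ is absolutely continuous. Its density $g_V$ satisfies $\|g_V\|_p\le C$ and $\|g_V(\cdot+y)-g_V\|_1\le C|y|^\kappa$ for all $y\in V$.
\item[(ii)] $\pi_V\nu'(E)\le C\,(\pi_V\nu(E))^\kappa$ for every Borel set $E\subset V$.
\end{itemize}
\end{thm}

Theorem \ref{thm-1} at $q=0$ gives a Gibbs measure of dimension $\dim_HK$. Applying Theorem \ref{thm-2}(i) to it, we obtain the following.

\begin{cor}
Assume {\rm(H1)--(H3)}. If $\dim_HK>k$, then $\inf_V\L^k(\pi_VK)>0$, where the infimum is over all $k$-dimensional subspaces.
\end{cor}

\begin{rem}
We comment on earlier work and on the scope of the results.
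\begin{itemize}
\item[(1)] The dimension of irreducible self-affine measures was determined by B\'ar\'any, Hochman and Rapaport \cite{BHR} for $d=2$, by Rapaport \cite{Rap} for $d=3$, and recently by Li, Pan and Zhang \cite{LPZ} in general. We need the same formula for Gibbs measures and prove it in Proposition \ref{pro-dim}. We claim no novelty for that formula. The $L^q$-spectra of planar measures of Hueter--Lalley type were studied in \cite{FK}.
\item[(2)] When $q_{j+1}<1$, the line $\beta_{j+1}q-1$ is the tangent to $T_j$ through $(0,-1)$. A tangent construction of this kind occurs for overlapping self-similar measures in \cite{BF21}. See also the planar example in \cite{BF13}.
\item[(3)] The dimension of all projections onto lines is computed in \cite{BKK}. Algom, Rodriguez Hertz and Wang \cite{ARW} give a criterion for absolute continuity of all projections, with planar self-affine examples. Jin and Sahlsten \cite{JS} treat self-similar measures. Theorem \ref{thm-2}(ii) is in the spirit of the equivalence theorem of Mauldin and Simon \cite{MS}, which is adapted in \cite{BF13} to diagonal or equal linear parts.
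\item[(4)] Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, building on work of Orponen and Shmerkin, showed that non-concentration of the directions at all scales suffices for sharp projection theorems. They point out that this property can fail for Furstenberg measures in higher dimensions. We use it only for one scalar function of the direction, in the form of a fractal uncertainty principle (cf.\ \cite{DJ}). Lemma \ref{lem-flat} is a simple case of the flattening theorems of \cite{RS,Kha}. Gaining regularity in one direction from entropy in two others is the idea of the high entropy method \cite{EK}.
\item[(5)] We do not treat $q>1$ or $q<0$, and our proof uses domination throughout.
\end{itemize}
\end{rem}

Section \ref{S2} collects known facts, and Section \ref{S3} proves the uncertainty principle. Theorem \ref{thm-2} is proved in Section \ref{S4} and Theorem \ref{thm-1} in Section \ref{S5}.

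\section{Preliminaries}\label{S2}

The letters $C,c,\kappa$ denote positive constants that may change from line to line. These constants, and those implied by $\lesssim$ and $\asymp$, may depend on the system, on the Gibbs measures under discussion and on a parameter $\e$. They never depend on words, scales, subspaces, or the pasts defined below. The constant implied by $O(\e)$ in an exponent does not depend on $\e$. The norm of a signed measure is its total variation.

A \emph{cut set} is a finite set of words whose cylinders partition $\Sigma$. For $r\le1$, let $\U_j(r)$ be the cut set of shortest prefixes $u$ with $s_j(u)\le r$. For these words $s_j(u)\asymp r$.

\subsection{Moving frames}
A \emph{past} is a left-infinite sequence $\om$ of symbols. Let $\Sigma^-$ be the space of pasts, and let $\om u$ denote $\om$ followed by the word $u$. By (H1) and \cite{BG}, there is a H\"older continuous flag $V_1(\om)\subset\dots\subset V_d(\om)=\R^d$ such that $V_k(\om u)=A_u^TV_k(\om)$ and
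\begin{equation}\label{jac}
\text{the Jacobian of $A_u^T$ on $V_k(\om)$ is }\asymp s_1(u)\cdots s_k(u).
\end{equation}
Since $\Sigma^-$ is totally disconnected, we can choose orthogonal matrices $O_\om$, H\"older in $\om$, whose first $k$ rows span $V_k(\om)$ for every $k$. We call $O_\om z$ the \emph{$\om$-coordinates} of $z$. We write $\pi_k^\om z\in\R^k$ for the first $k$ of them.

The matrix $O_\om A_uO_{\om u}^{-1}$ is lower triangular. By \eqref{jac}, its diagonal entries satisfy $|a_j|\asymp s_j(u)$. For $i>j$, its minor with rows $1,\dots,j-1,i$ and columns $1,\dots,j$ equals $a_1\cdots a_{j-1}$ times the $(i,j)$ entry. This minor is at most $s_1(u)\cdots s_j(u)$ in modulus. Hence
\begin{equation}\label{ND}
O_\om A_uO_{\om u}^{-1}=ND,\qquad D={\rm diag}(a_1,\dots,a_d),\quad |a_j|\asymp s_j(u),
\end{equation}
where $N$ is lower triangular and unipotent, and $\|N^{\pm1}\|\lesssim1$. In particular, $\log s_j(u)$ is, up to a bounded error, a Birkhoff sum of a H\"older function $\psi_j$ on the two-sided shift.

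Call $\br=(r_1,\dots,r_j)$ \emph{ordered} if $0<r_1\le\dots\le r_j$. Then $\br/u:=(r_i/s_i(u))_{i\le j}$ is also ordered. Put
$$
B^\om(z,\br)=\{z':\ |(O_\om(z'-z))_i|\le r_i\text{ for }1\le i\le j\}.
$$
For $j=0$ this set is $\R^d$. Bounded lower triangular maps preserve ordered boxes up to constants. So \eqref{ND} gives
\begin{equation}\label{box1}
B^{\om u}(z,c\,\br/u)\subset f_u^{-1}B^\om(f_uz,\br)\subset B^{\om u}(z,C\,\br/u).
\end{equation}
Similarly, let $\br$ be ordered of length greater than $j$, and let $\br'$ consist of its first $j$ entries. If $s_{j+1}(u)\le r_{j+1}$ and $z\in K$, then
\begin{equation}\label{box2}
f_u\big(K\cap B^{\om u}(z,\br'/u)\big)\subset B^\om(f_uz,C\br).
\end{equation}

\subsection{Gibbs measures}
The following facts are standard \cite{Bow,You}. Let $\nu$ be a Gibbs measure. We write points of the two-sided shift as $(\om,x)\in\Sigma^-\times\Sigma$. Let $\nu^-$ be the law of $\om$ under the natural extension of $\nu$, and let $\nu_\om$ be the conditional law of $x$ given $\om$.

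We have $\nu_\om\asymp\nu$ as measures. The conditional law of $\sigma^{|u|}x$ given $x\in[u]$ is $\asymp\nu$. Likewise, the conditional law of $\om^\circ$, given that the past has the form $\om^\circ w$, is $\asymp\nu^-$. For every cut set $\U$,
\begin{equation}\label{dec}
\nu_\om=\sum_{u\in\U}\nu_\om[u]\,f_u\nu_{\om u}\ \text{ on }K,\qquad \|\nu_{\om u}-\nu_{\om'u}\|\lesssim e^{-c|u|}.
\end{equation}
For a continuous function on the two-sided shift and $\e>0$, the $n$-th Birkhoff average differs from the mean by more than $\e$ with probability $\lesssim e^{-\kappa n}$. All these estimates are locally uniform in the potential, for a fixed H\"older norm.

Write $h=h(\nu)$ for the entropy. Put $\chi_j=\chi_j(\nu)=-\int\psi_j$, the integral being taken over the natural extension. Then $0<\chi_1<\dots<\chi_d$.

\subsection{The Ledrappier--Young formula}
For $0\le j\le d$, let $h_j$ be the conditional entropy of $x_1$ given $(\om,\pi_j^\om\Pi x)$. Put
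$$
\delta_j=(h_{j-1}-h_j)/\chi_j,\qquad \Delta_j=\delta_1+\dots+\delta_j .
$$
Since $\nu_\om\asymp\nu$, the following is a special case of \cite[Theorems 1.3 and 1.4]{Fen}.

\begin{thm}[Feng]\label{thm-LY}
The measure $\nu$ on $K$ is exact dimensional, of dimension $\Delta_d$. For $\nu^-$-a.e.\ $\om$ and each $j$, the measure $\pi_j^\om\nu$ is exact dimensional, of dimension $\Delta_j$. Almost all its conditional measures on lines parallel to the $j$-th axis are exact dimensional, of dimension $\delta_j$.
\end{thm}

In particular $0\le\delta_j\le1$. We have $h_0=h$. We also have $h_d=0$. Indeed, $f_wK\subset U$ for some word $w$, and almost every $x$ contains $w$. So $\Pi\sigma x\in U$ almost surely. Then $\Pi x\in f_{x_1}(U)$, which is disjoint from $f_iK\subset f_i(\overline U)$ for $i\ne x_1$. Therefore
\begin{equation}\label{hsum}
h=\delta_1\chi_1+\dots+\delta_d\chi_d .
\end{equation}
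This is our only use of (H3).

\section{An uncertainty principle for the directions}\label{S3}

Fix a Gibbs measure $\nu$ and $1\le k<d$. Let $v(\om)\in\wedge^k\R^d$ be the wedge product of the first $k$ rows of $O_\om$. A \emph{$C_0$-slope} is a random variable on $(\Sigma^-,\nu^-)$ of the form $\theta=\ell_1(v)/\ell_2(v)$. Here $\ell_1,\ell_2$ are linear functionals such that
$$
|\ell_1|,|\ell_2|\le C_0,\qquad |\ell_1\wedge\ell_2|\ge C_0^{-1},\qquad |\ell_2(v(\om))|\ge C_0^{-1}\ \text{ for all }\om .
$$
In this section constants may depend on $C_0$, but not otherwise on $\theta$. We write $e(t)=e^{2\pi it}$.

\begin{lem}\label{lem-flat}
For every $\e>0$ there is an integer $n_0$ such that the sum $S$ of $n_0$ independent copies of a $C_0$-slope satisfies
$$
\Pr(|S-t|\le1/\lambda)\lesssim\lambda^{\e-1}\qquad\text{for all }t\in\R,\ \lambda\ge1.
$$
\end{lem}

\begin{proof}
The span of $v(\Sigma^-)$ is invariant under the maps $\wedge^kA_i^T$. By (H2) it is the whole space. Compactness and the full support of $\nu^-$ then give
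\begin{equation}\label{nc}
\nu^-\{|\ell(v)|\ge c|\ell|\}\ge c\qquad\text{for every functional }\ell .
\end{equation}
For a word $w$, put $\ell_i^w=\ell_i\circ\wedge^kA_w^T$ and $\varsigma(w)=|\ell^w_1\wedge\ell^w_2|/|\ell_2^w|^2$. Then $\theta(\om w)=\ell_1^w(v(\om))/\ell_2^w(v(\om))$. By \eqref{jac}, $|\ell_2^w(v(\om))|\asymp|\ell_2^w|$ for all $\om$. On the set of pasts ending in $w$, we claim:
\begin{itemize}
\item[(a)] the oscillation of $\theta$ is $\lesssim\varsigma(w)$;
\item[(b)] for each $t$, the conditional probability that $|\theta-t|\ge c\,\varsigma(w)$ is at least $c$.
\end{itemize}
For (a), let $t=\theta(\om_0w)$ for some past $\om_0$. The functional $\ell_1^w-t\ell_2^w$ vanishes at $v(\om_0)$. So its angle with $\ell_2^w$ is bounded below, and its norm is $\lesssim\varsigma(w)|\ell_2^w|$. For (b), apply \eqref{nc} to $\ell_1^w-t\ell_2^w$, whose norm is at least $\varsigma(w)|\ell_2^w|$ for every $t$.

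Clearly $\varsigma(\emptyset)\asymp1$ and $\varsigma(iw)\asymp\varsigma(w)$. By (b) and the continuity of $\theta$, we have $\varsigma(w)\to0$ as $|w|\to\infty$. For $\lambda\ge1$, let $\G_\lambda$ be the $\sigma$-algebra generated by the shortest final word $w$ of the past with $\varsigma(w)\le c_1/\lambda$. If $c_1$ is small, then given $\G_\lambda$ the variable $\lambda\theta$ lies in an interval of length $1/4$ and has variance at least $c$. Since $\G_\lambda$ increases with $\lambda$, there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{char}
\big|\E\big(e(\xi\theta)\mid\G_\lambda\big)\big|\le\vartheta\qquad\text{whenever }|\xi|\ge\lambda .
\end{equation}

Put $\Lambda=\vartheta^{-n_0}$, and let $\F_j$ be generated by the $\sigma$-algebras $\G_{\Lambda^j}$ of the $n_0$ copies. Given $\F_j$, the copies are independent. Esseen's concentration inequality and \eqref{char} give
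$$
\Pr\big(|S-t|\le2n_0\Lambda^{-j-1}\mid\F_j\big)\le Cn_0\Lambda^{-j-1}\big(\Lambda^j+\Lambda^{j+1}\vartheta^{n_0}\big)=2Cn_0/\Lambda,
$$
with $C$ absolute. Let $E_j\in\F_j$ be the event that $\Pr(|S-t|\le\Lambda^{-j}\mid\F_j)>0$. Up to null sets, $E_{j+1}\subset E_j$ and
$$
\{|S-t|\le\Lambda^{-j}\}\subset E_j\subset\{|S-t|\le2n_0\Lambda^{-j}\}.
$$
Hence $\Pr(E_j)\le(2Cn_0/\Lambda)^j$. It remains to choose $n_0$ with $2Cn_0\le\Lambda^\e$.
\end{proof}

\begin{pro}\label{pro-fup}
For every $\delta\in(0,1]$ there is $\kappa_0>0$ with the following property. Let $0<\rho<1$ and $M\ge\rho^{-\delta}$. Let $\mathcal B\subset\rho\Z\cap[-C_0,C_0]$ have at most $M$ elements, and suppose that $C_0^{-1}\rho^{-1+\delta/3}\le|\lambda|\le C_0\rho^{-1}$. Then, for every $C_0$-slope $\theta$ and all complex numbers $c_b$,
$$
\E\Big|\sum_{b\in\mathcal B}c_b\,e(\lambda\theta b)\Big|^2\lesssim\rho^{\kappa_0}M\sum_{b\in\mathcal B}|c_b|^2 .
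$$
\end{pro}

\begin{proof}
Apply Lemma \ref{lem-flat} with $\e=\delta/3$, and let $S'$ be an independent copy of $S$. The variable $X=\lambda\rho(S-S')$ is bounded. It lies in any given interval of length $\rho$ with probability $\lesssim|\lambda|^{\delta/3-1}$. Using the Fej\'er kernel, we get
$$
\sum_{|n|\le2C_0/\rho}\big|\E\,e(\lambda\rho n\theta)\big|^{2n_0}\lesssim\rho^{-1}\,\E\min\Big\{1,\frac{\rho^2}{{\rm dist}(X,\Z)^2}\Big\}\lesssim\rho^{-1}|\lambda|^{\delta/3-1}\lesssim\rho^{-2\delta/3}.
$$
By H\"older's inequality, for each $b\in\mathcal B$,
$$
\sum_{b'\in\mathcal B}\big|\E\,e(\lambda\theta(b-b'))\big|\lesssim M\big(\rho^{-2\delta/3}/M\big)^{1/(2n_0)}\le M\rho^{\delta/(6n_0)} .
$$
Expand the square in the statement and use $|c_bc_{b'}|\le(|c_b|^2+|c_{b'}|^2)/2$.
\end{proof}

\section{Projections of Gibbs measures}\label{S4}

\subsection{Smoothing in the last coordinate}
Fix a Gibbs measure $\nu$, an integer $1\le k<d$, and numbers $\Delta\in[0,k]$ and $\delta\in(0,1]$. Let $\varphi\ge0$ be a smooth radial function on $\R^k$, with integral one and support in the unit ball. Put $\varphi_r=r^{-k}\varphi(\cdot/r)$ and $\Phi_r=\varphi_r*\varphi_r$. Write $\nabla_tg=g(\cdot-te_k)-g$, where $e_k$ is the last basis vector of $\R^k$.

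If $s_{k+1}(w)/s_k(w)\le r^{1/2}$, then $|w|\gtrsim\log(1/r)$. So there is $c_0\in(0,1/4)$ such that, for these words and all $i,\om,\om'$,
\begin{equation}\label{c0}
\frac{s_{i+1}(w)}{s_i(w)}+\|O_{\om w}-O_{\om'w}\|+\|\nu_{\om w}-\nu_{\om'w}\|\lesssim r^{2c_0}.
\end{equation}
For small $r$, put
$$
\rho=r^{c_0},\qquad\gamma=c_0\delta/9 .
$$
Let $z=O_\om\Pi x$. We call a set $G\subset\Sigma$ \emph{$(\om,r,\e)$-regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] For each cube $Q\subset\R^k$ of side $r$ and each interval $J$ of length $\rho$,
$$\nu\{x\in G:\ (z_1,\dots,z_k)\in Q,\ z_{k+1}\in J\}\le r^{\Delta-\e}\rho^\delta.$$
\item[(R2)] For each cube $Q\subset\R^k$ of side $\rho$, the set $\{z_{k+1}:\ x\in G,\ (z_1,\dots,z_k)\in Q\}$ is covered by at most $r^{-\e}\rho^{-\delta}$ intervals of length $\rho$.
\end{itemize}

\begin{pro}\label{pro-smooth}
There is $\kappa_1>0$, independent of $\e$, with the following property. Let $r$ be small and $|t|\le r^{1-\gamma}$. For each past $\om$, let $G_\om$ be $(\om,r,\e)$-regular, and let $E_\om\subset\R^k$ satisfy $\L^k(E_\om)\le r^{k-\Delta-\e}$. Assume that these sets depend measurably on $\om$. Then
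$$
\int\!\!\int_{E_\om}\big|\nabla_t(\pi_k^\om\nu_\om*\Phi_r)\big|\,d\L^k\,d\nu^-(\om)\lesssim r^{\kappa_1-3\e/2}+\int\nu(\Sigma\setminus G_\om)\,d\nu^-(\om).
$$
\end{pro}

\begin{proof}
\emph{Step 1: resampling the distant past.} Put $\eta=r^{1+\gamma}/\rho$, so that $r<\eta<r^{1/2}$. Let $\om$ have law $\nu^-$. Write $\om=\om^\circ w$, where $w$ is the shortest final word with $s_{k+1}(w)/s_k(w)\le\eta$. Let $\om'=\om^\bullet w$ be a conditionally independent copy of $\om$ given $w$. Then $\om'$ also has law $\nu^-$. So we may fix $\om$ and bound the average over $\om^\bullet$ of
$$
I(\om')=\int_{E_{\om'}}\big|\pi_k^{\om'}\nu_{\om'}*\nabla_t\Phi_r\big|\,d\L^k .
$$
Up to a constant factor, we may take $\om^\bullet$ to have law $\nu^-$.

Let $(U_1\,|\,U_2)$ be the first $k$ rows of $O_{\om'}O_\om^{-1}$, with $U_1$ square. By \eqref{c0}, $\|U_1-{\rm Id}\|\lesssim r^{2c_0}$. In $\om$-coordinates $z=(z',z'')\in\R^k\times\R^{d-k}$, the map $\pi_k^{\om'}$ is
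$$
z\mapsto U_1(z'+\Theta z''),\qquad\Theta=U_1^{-1}U_2 .
$$
Let $ND$ and $N'D'$ be the factorizations \eqref{ND} for $(\om^\circ,w)$ and $(\om^\bullet,w)$. Then
$$
O_{\om'}O_\om^{-1}=(N'D')^{-1}\,\big(O_{\om^\bullet}O_{\om^\circ}^{-1}N\big)\,D .
$$
Let $(Z_1\,|\,Z_2)$ be the first $k$ rows of the bounded matrix $O_{\om^\bullet}O_{\om^\circ}^{-1}N$. Since $N'D'$ is lower triangular, we get $|\det Z_1|\asymp|\det U_1|\asymp1$ and
$$
\Theta_{ij}=\frac{a_j}{a_i}\,(Z_1^{-1}Z_2)_{ij}\qquad(1\le i\le k<j\le d),
$$
where the $a_i$ are the entries of $D$. By \eqref{c0}, every entry other than $\Theta_{k,k+1}$ is $O(\eta r^{2c_0})$, and hence $O(r^{1+\gamma})$. The remaining entry is $\eta'\theta$. Here $\eta'=a_{k+1}/a_k$ satisfies $|\eta'|\asymp\eta$, and $\theta=(Z_1^{-1}Z_2)_{k,k+1}$.

By Cramer's rule, $\theta$ is a ratio of two minors of $(Z_1\,|\,Z_2)$, with denominator $\det Z_1$. Each of them is the inner product of $v(\om^\bullet)$ with a wedge of columns of $O_{\om^\circ}^{-1}N$. That matrix and its inverse are bounded. So $\theta$, as a function of $\om^\bullet$, is a $C_0$-slope, with $C_0$ independent of $\om$ and $r$. Let $b(z)\in\rho\Z$ be $z_{k+1}$ rounded down. As $\eta\rho=r^{1+\gamma}$, we obtain on $K$
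\begin{equation}\label{shear}
z'+\Theta z''=z'+\eta'\theta\,b(z)\,e_k+O(r^{1+\gamma}).
\end{equation}

\emph{Step 2: reduction to an $L^2$ bound.} For each cube $Q$ of the $\rho$-grid in $\R^k$ and each $b\in\rho\Z$, restrict $\nu_\om$ to $\{x\in G_\om:\ z'\in Q,\ b(z)=b\}$. Let $\zeta_{Q,b}$ be the image of this restriction under $x\mapsto z'$. Put
$$
g_{Q,b}=\zeta_{Q,b}*\varphi_r,\qquad \Gamma_Q=\sum_b\,(g_{Q,b}*\nabla_t\varphi_r)(\cdot-\eta'\theta be_k).
$$
We make four changes in $I(\om')$.
\begin{itemize}
\item Replace $\nu_{\om'}$ by $\nu_\om$. This costs $O(r^{2c_0})$.
\item Restrict to $G_\om$. This costs $O(\nu(\Sigma\setminus G_\om))$.
\item Change variables by $U_1$, and replace the transformed kernel by $\nabla_t\Phi_r$. This costs $O(r^{2c_0-\gamma})$.
\item Drop the error term in \eqref{shear}. This costs $O(r^\gamma)$, since the gradient of the kernel has $L^1$ norm $O(1/r)$.
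\end{itemize}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{I}
I(\om')\lesssim r^\gamma+\nu(\Sigma\setminus G_\om)+r^{(k-\Delta-\e)/2}\Big\|\sum_Q\Gamma_Q\Big\|_2 .
\end{equation}

\emph{Step 3: the $L^2$ bound.} Each $\Gamma_Q$ is supported in $3Q$, so $\|\sum_Q\Gamma_Q\|_2^2\lesssim\sum_Q\|\Gamma_Q\|_2^2$. By Plancherel's theorem,
$$
\|\Gamma_Q\|_2^2=\int\big|(e(-t\xi_k)-1)\,\widehat\varphi(r\xi)\big|^2\,\Big|\sum_b\widehat g_{Q,b}(\xi)\,e(-\eta'\xi_k\theta b)\Big|^2d\xi .
$$
By (R2), the sum has $\lesssim r^{-\e}\rho^{-\delta}$ non-zero terms. If $|\xi_k|\le r^{-1+2\gamma}$ or $|\xi_k|\ge r^{-1-\gamma}$, the first factor is $O(r^{2\gamma})$, and we bound the second by Cauchy--Schwarz. Otherwise
$$
\rho^{-1+\delta/3}=r^{3\gamma}/\rho\lesssim|\eta'\xi_k|\lesssim1/\rho,
$$
and Proposition \ref{pro-fup} applies to the average over $\om^\bullet$. With $\kappa_1=\min\{\gamma,c_0\kappa_0/2\}$, we get
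$$
\E\|\Gamma_Q\|_2^2\lesssim r^{2\kappa_1-\e}\rho^{-\delta}\sum_b\|g_{Q,b}\|_2^2 .
$$
By (R1), $\|g_{Q,b}\|_\infty\lesssim r^{\Delta-k-\e}\rho^\delta$. Also $\sum_{Q,b}\|g_{Q,b}\|_1\le1$. Hence
$$
\E\Big\|\sum_Q\Gamma_Q\Big\|_2^2\lesssim r^{2\kappa_1-2\e+\Delta-k}.
$$
Inserting this in \eqref{I} completes the proof.
\end{proof}

In what follows, $\mathcal M$ denotes averaging over the translations by $te_k$, against a fixed smooth probability density rescaled to $|t|\le(r/2)^{1-\gamma}$. Proposition \ref{pro-smooth} remains true with $\mathcal M-{\rm Id}$ in place of $\nabla_t$, at both scales $r$ and $r/2$.

\subsection{The dimension of Gibbs measures}

\begin{pro}\label{pro-dim}
Let $\nu$ be a Gibbs measure. If $\delta_{k+1}>0$, then $\delta_k=1$. Consequently $h_j=\max\{0,\,h-\chi_1-\dots-\chi_j\}$ for all $j$, and
$$
\dim\nu=j+\frac{h-\chi_1-\dots-\chi_j}{\chi_{j+1}}
$$
for any $j$ such that the last fraction lies in $[0,1]$.
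\end{pro}

\begin{proof}
The consequences follow from the first claim, \eqref{hsum} and Theorem \ref{thm-LY}. Suppose that $\delta_{k+1}>0$ and $\delta_k<1$. Take $\Delta=\Delta_k$ and $\delta=\delta_{k+1}$, and fix $\e>0$ with $2\e<\min\{\kappa_1,\gamma(1-\delta_k)\}$.

Say that an event is \emph{likely} if its $\nu^-\times\nu$-measure tends to $1$ as $r\to0$. Cubes and intervals are the grid cells that contain the point, in $\om$-coordinates. By Theorem \ref{thm-LY}, for fixed $a\in(0,1]$ it is likely that the $j$-dimensional cube of side $r^a$ has mass between $r^{a\Delta_j+\e/4}$ and $r^{a\Delta_j-\e/4}$.

Let $Q$ be the $(j-1)$-dimensional cube of side $r$, and let $J$ be the interval of length $r^a$ containing $z_j$. The ratio $\nu(J\mid Q)/\nu(J\mid z_1,\dots,z_{j-1})$ has expectation at most $1$. The statement on conditional measures in Theorem \ref{thm-LY} therefore shows that it is likely that
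\begin{equation}\label{QJ}
\pi_j^\om\nu(Q\times J)\le r^{\Delta_{j-1}+a\delta_j-\e/2}.
\end{equation}

Let $G_\om$ be the set where \eqref{QJ} holds for $(j,a)=(k+1,c_0)$ and the cube estimates hold for $a=c_0$ and $j=k,k+1$. Then $G_\om$ is likely, and it is $(\om,r,\e)$-regular for small $r$. Let $E_\om$ be the $2r$-neighbourhood of the union of the $r$-cubes with $\pi_k^\om\nu$-mass at least $r^{\Delta+\e/2}$. Then $\L^k(E_\om)\le r^{k-\Delta-\e}$. Put $g_\om=\pi_k^\om\nu_\om*\Phi_r$. The mean over $\om$ of $\int_{E_\om}g_\om$ tends to $1$. By Proposition \ref{pro-smooth}, so does the mean of $\int_{E_\om}\mathcal Mg_\om$.

Now use \eqref{QJ} with $(j,a)=(k,1-\gamma)$. After discarding a part of $\nu_\om$ of mean mass $o(1)$, we have
$$
\mathcal Mg_\om\lesssim r^{\Delta-k+\gamma(1-\delta_k)-\e/2}.
$$
So the mean of $\int_{E_\om}\mathcal Mg_\om$ tends to $0$, a contradiction.
\end{proof}

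In particular, $\dim\nu>k$ if and only if $h>\chi_1+\dots+\chi_k$.

\subsection{The proof of Theorem \ref{thm-2}(i)}
We now need regular sets whose complements have polynomially small mass. Fix a ball $B$ that contains the $1$-neighbourhood of $K$ and satisfies $f_i(B)\subset B$ for all $i$.

\begin{lem}\label{lem-count}
Let $\nu$ be a Gibbs measure and $\e>0$. There are sets $W_n\subset\A^n$, whose cylinders have total mass at least $1-Ce^{-\kappa n}$, with the following properties.
\begin{itemize}
\item[(a)] If $u\in W_n$, then $\nu[u]\le e^{-n(h-\e)}$, and $|\log s_i(u)+n\chi_i|\le\e n$ for all $i$.
\item[(b)] For all $\om$ and $j$, each point of $\R^j$ lies in at most $e^{n(h_j+\e)}$ of the sets $\pi_j^\om f_u(B)$, $u\in W_n$.
\end{itemize}
\end{lem}

\begin{proof}
Property (a) follows from the large deviation estimate. For (b), fix $j$. Approximate the conditional law of $x_1$ given $(\om,\pi_j^\om\Pi x)$ by a strictly positive probability vector $(p(i\mid\om,y))_{i\in\A}$ that is continuous in $(\om,y)\in\Sigma^-\times\R^j$. We can arrange that the continuous function
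$$
\phi(\om,x)=-\log p(x_1\mid\om,\pi_j^\om\Pi x)
$$
has mean at most $h_j+\e/3$. Changing $\om$, or the symbols after $x_n$, changes the Birkhoff sum $S_n\phi$ by $o(n)$, uniformly. Keep in $W_n$ only those $u$ for which $S_n\phi\le n(h_j+2\e/3)$ somewhere on $\Sigma^-\times[u]$. This removes exponentially small mass.

In $\om$- and $\om u$-coordinates, $f_u$ induces an invertible affine map of $\R^j$. Given $y\in\R^j$, let $y_u$ be the preimage of $y$ under this map. The numbers
$$
p_y(u)=\prod_{l=0}^{n-1}p\big(u_{l+1}\mid\om u_{|l},\,y_{u_{|l}}\big),\qquad u\in\A^n,
$$
sum to $1$. Here $u_{|l}$ is the prefix of length $l$. Suppose that $y\in\pi_j^\om f_u(B)$ and $x\in[u]$. Then $y_{u_{|l}}$ is within $Ce^{-c(n-l)}$ of $\pi_j^{\om u_{|l}}\Pi\sigma^lx$. So $-\log p_y(u)=S_n\phi(\om,x)+o(n)$. For $u\in W_n$ and large $n$, this gives $p_y(u)\ge e^{-n(h_j+\e)}$, which proves (b). For small $n$ take $W_n=\emptyset$.
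\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}(i)]
For a measure $\zeta$ on a Euclidean space, put $\Omega(\zeta,t)=\sup_{|y|\le t}\|\zeta(\cdot+y)-\zeta\|$. We show by induction on $k<\dim\nu$ that
\begin{equation}\label{sob}
\Omega(\pi_V\nu_\om,t)\lesssim t^\kappa\qquad\text{for all $\om$ and all $V$ of dimension $k$.}
\end{equation}
By Proposition \ref{pro-dim}, $\Delta_k=k$ and $\delta_{k+1}>0$. Take $\Delta=k$ and $\delta=\delta_{k+1}$. Put $\Psi_r=\Phi_{r/2}-\Phi_r$. This kernel has mean zero, so $\|\zeta*\Psi_r\|_1\le2\,\Omega(\zeta,2r)$.

\emph{Step 1: regular sets.} Choose $n'\asymp\log(1/r)$ such that $s_1\le r$ on $\A^{n'}$. For $u\in W_{n'}$, the set $\pi_k^\om f_u(B)$ has diameter $O(r)$ and volume $\asymp s_1(u)\cdots s_k(u)$. Compare volumes, using Lemma \ref{lem-count} and $h_k=h-\sum_{i\le k}\chi_i$. For each $\om$ and each cube $Q$ of side $r$, this gives
\begin{equation}\label{flat}
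\nu\{x:\ x_{|n'}\in W_{n'},\ \pi_k^\om\Pi x\in Q\}\lesssim r^{k-O(\e)}.
\end{equation}
Let $n=\lfloor\log(1/\rho)/\chi_{k+1}\rfloor$. Let $G$ be the union of the cylinders $[uu']$ with $u\in W_n$ and $u'\in W_{n'}$. Then $\nu(\Sigma\setminus G)\lesssim r^\kappa$.

For $u\in W_n$ we have $s_{k+1}(u)=\rho\, r^{O(\e)}$. For $j\le k+1$, the set $\pi_j^\om f_u(B)$ contains the $cs_{k+1}(u)$-neighbourhood of $\pi_j^\om f_u(K)$. So by Lemma \ref{lem-count}(b), a cube of side $\rho$ in $\R^j$ meets at most $e^{nh_j}r^{-O(\e)}$ of the sets $\pi_j^\om f_u(K)$, $u\in W_n$.

Use this with $j=k+1$. Inside each cylinder $[u]$, use \eqref{box1} and then \eqref{flat} for the past $\om u$. The mass in (R1) is then at most
$$
r^{-O(\e)}\,e^{nh_{k+1}}\cdot e^{-nh}\cdot r^ke^{n(\chi_1+\dots+\chi_k)}=r^{k-O(\e)}e^{-n\delta\chi_{k+1}}\asymp r^{k-O(\e)}\rho^\delta .
$$
Condition (R2) is trivial if $\delta=1$. If $\delta<1$, then $h_{k+1}=0$ and $e^{nh_k}\asymp\rho^{-\delta}$. So at most $\rho^{-\delta}r^{-O(\e)}$ of the sets $f_uK$ lie over a given $\rho$-cube of $\R^k$. On the part of each of them over this cube, $z_{k+1}$ varies by $O(\rho+s_{k+1}(u))$, by \eqref{ND}. Hence $G$ is $(\om,r,O(\e))$-regular for every $\om$.

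Fix $\e$ small compared with $\kappa_1$, and let $E_\om$ be a large fixed ball. Proposition \ref{pro-smooth}, at the scales $r$ and $r/2$, gives
\begin{equation}\label{high}
\int\big\|(\mathcal M-{\rm Id})(\pi_k^\om\nu_\om*\Psi_r)\big\|_1\,d\nu^-(\om)\lesssim r^\kappa .
\end{equation}

\emph{Step 2: the other coordinates.} We claim that $\Omega(\mathcal M\pi_k^\om\nu_\om,2r)\lesssim r^\kappa$ for every $\om$. For $k=1$ this is clear, since $\mathcal M$ smooths at scale $r^{1-\gamma}$. For $k\ge2$, decompose $\nu_\om$ over $\U_k(r^{1-\gamma/2})$. Up to translation, $\pi_k^\om f_u\nu_{\om u}$ is the image of $\pi_k^{\om u}\nu_{\om u}$ under $N_1D_1$, the upper left $k\times k$ block of \eqref{ND}.

Set the $k$-th coordinate equal to zero before applying $N_1D_1$. This moves points by $O(s_k(u))$ in the direction $e_k$, which costs $O(r^{\gamma/2})$ once $\mathcal M$ is applied. Any $y$ with $|y|\le2r$ can be written as $N_1(y',0)+te_k$ with $|y'|+|t|\lesssim r$. The translation by $te_k$ costs $O(r^\gamma)$. The translation by $N_1(y',0)$ costs at most $\Omega(\pi_{k-1}^{\om u}\nu_{\om u},Cr/s_{k-1}(u))$. Since $r/s_{k-1}(u)\lesssim r^{\gamma/2}$, the claim follows from the induction hypothesis.

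The claim and \eqref{high} give $\int\|\pi_k^\om\nu_\om*\Psi_r\|_1\,d\nu^-\lesssim r^\kappa$. Summing over the scales $2^{-l}r$, $l\ge0$, we get $\int\|\pi_k^\om\nu_\om-\pi_k^\om\nu_\om*\Phi_r\|\,d\nu^-\lesssim r^\kappa$. Taking $r=\sqrt t$ yields
\begin{equation}\label{avg}
\int\Omega(\pi_k^\om\nu_\om,t)\,d\nu^-(\om)\lesssim t^\kappa .
\end{equation}

\emph{Step 3: Jacobians.} Let $J_V(u)$ be the Jacobian of $A_u^T$ on $V$, divided by $s_1(u)\cdots s_k(u)$. We claim that, uniformly in $V$,
\begin{equation}\label{JV}
\nu\big\{x:\ \inf_nJ_V(x_{|n})<t\big\}\lesssim t^\kappa .
\end{equation}
Put $B_u=\wedge^kA_u$. By (H1), the longest axis of the image of the unit ball under $B_{x_{|n}}$ converges, uniformly in $x$, to a line $l(x)$. We have $l(ix)=B_il(x)$, so by (H2) these lines span $\wedge^k\R^d$. Hence there is $n_1$ with the following property. For each unit vector $v$ there is $w\in\A^{n_1}$ such that $|B_{ww'}^Tv|\ge c\|B_{ww'}\|$ for all words $w'$.

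Let $v$ span $\wedge^kV$, and read $x$ in blocks of length $n_1$. After any prefix $u$, the next block is the word $w$ associated with $B_u^Tv/|B_u^Tv|$ with conditional probability at least $c$. If this first happens at the $l$-th block, then $\inf_nJ_V(x_{|n})\ge c^l$. This proves \eqref{JV}.

\emph{Step 4: all subspaces.} Fix $V$ and a past $\om_1$, and identify $V$ isometrically with $\R^k$. Let $\U$ be the cut set of shortest prefixes with $s_k(u)s_{k+1}(u)\le r^2$. For $u\in\U$ we have $|u|\asymp\log(1/r)$. By (H1) there is $a>0$ such that $s_{k+1}(u)\lesssim r^{1+a}$ and $s_k(u)\gtrsim r^{1-a}$ for these words. For any past $\om$, \eqref{ND} gives
$$
\pi_Vf_u(z)={\rm const}+YD_1\pi_k^{\om u}z+O(s_{k+1}(u))\qquad(z\in K),
$$
where $Y$ is the bounded matrix formed by the first $k$ columns of $\pi_VO_\om^{-1}N$. Comparing the $k\times k$ minors of $\pi_VO_\om^{-1}ND$, we see that $|\det Y|\ge cJ_V(u)-Cr^{2a}$. So if $J_V(u)\ge r^{a/2}$, then $\|(YD_1)^{-1}\|\lesssim r^{-1+a/2}$. For such $u$, using \eqref{dec} to replace $\nu_{\om_1u}$ by $\nu_{\om u}$, we get
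$$
\|\pi_Vf_u\nu_{\om_1u}*\Psi_r\|_1\lesssim e^{-c|u|}+r^a+\Omega\big(\pi_k^{\om u}\nu_{\om u},Cr^{a/2}\big).
$$
Integrate over $\om$ and sum with the weights $\nu_{\om_1}[u]$. For each of the $O(\log(1/r))$ possible lengths of $u$, the resulting distribution of $\om u$ is $\lesssim\nu^-$, so \eqref{avg} applies. The remaining words have total mass $\lesssim r^\kappa$, by \eqref{JV}. Therefore
\begin{equation}\label{LP}
\|\pi_V\nu_{\om_1}*\Psi_r\|_1\lesssim r^\kappa .
\end{equation}
Summing over scales as in Step 2 gives absolute continuity and \eqref{sob}. This closes the induction.

Finally, $\|\pi_V\nu_{\om_1}*\Psi_r\|_\infty\lesssim r^{-k}$. Interpolating with \eqref{LP} bounds the densities in $L^p$ for some $p>1$. Averaging over $\om_1$ gives the statement for $\nu$.
\end{proof}

\begin{rem}\label{rem-unif}
The constants in Theorem \ref{thm-2}(i) are locally uniform in the potential. Indeed, for each $k$ the proof uses a single value of $\e$. For all nearby potentials, the same sets $W_n$ have exponentially small complement, and they satisfy Lemma \ref{lem-count} for large $n$ with the numbers $h,\chi_i,h_j$ of $\nu$ and with $2\e$ in place of $\e$. The rest of the proof uses only these numbers and the estimates of Section 2.2.
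\end{rem}

\subsection{The proof of Theorem \ref{thm-2}(ii)}
The asserted relation between $\nu'$ and $\nu$ is transitive. We first use this to reduce to nearby measures.

Let $\psi=\psi_1+\dots+\psi_k$. Let $\phi$ be the potential of a Gibbs measure of dimension greater than $k$. Let $\nu_t$ be the Gibbs measure of $\psi+t(\phi-\psi)$, and let $\mathcal P(t)$ be the pressure of this potential. Then
$$
h(\nu_t)-\sum_{i\le k}\chi_i(\nu_t)=\mathcal P(t)-t\mathcal P'(t).
$$
This is non-increasing on $[0,1]$, because $\mathcal P$ is convex, and it is positive at $t=1$. By Proposition \ref{pro-dim}, $\dim\nu_t>k$ for all $t\in[0,1]$. So every Gibbs measure of dimension greater than $k$ is joined to $\nu_0$ by a path of such measures. By Remark \ref{rem-unif} and weak continuity, $t\mapsto\pi_V\nu_t$ is continuous in total variation, uniformly in $V$. We may therefore assume that $\|\pi_V\nu-\pi_V\nu'\|\le1/2$ for all $V$. Then there is $t_0>0$ such that
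\begin{equation}\label{overlap}
\nu'\{x:\ g_V(\pi_V\Pi x)\ge t_0\}\ge1/4\qquad\text{for all }V,
\end{equation}
where $g_V$ is the density of $\pi_V\nu$.

Fix $z_0\in K$ and a small $a>0$. Put
$$
R_n(V,x)=(g_V*\Phi_{e^{-an}})(\pi_Vf_{x_{|n}}z_0).
$$
This depends on $x$ only through $x_{|n}$. The function $g_V*\Phi_r$ is $O(r^{-k-1})$-Lipschitz, and it is within $O(r^\kappa)$ of $g_V$ in $L^1$. The density of $\pi_V\nu'$ is bounded in $L^p$. So Chebyshev's and H\"older's inequalities give $\kappa_2>0$ such that
\begin{equation}\label{Rn}
\nu'\big\{x:\ |R_n(V,x)-g_V(\pi_V\Pi x)|>e^{-\kappa_2n}\big\}\lesssim e^{-\kappa_2n}.
\end{equation}

Fix a large integer $n_2$, and run the following trial on $(V,x)$. It fails at time $n_2$ if $R_{n_2}<t_0/2$. Otherwise it fails at the first $n>n_2$ with $|R_n-R_{n-1}|>2e^{-\kappa_2(n-1)}$. If it never fails, it succeeds. By \eqref{overlap} and \eqref{Rn}, the following hold uniformly in $V$.
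\begin{itemize}
\item The trial succeeds with $\nu'$-probability at least $1/8$.
\item It fails at time $n$ with probability $\lesssim e^{-\kappa_2n}$.
\item On success, $g_V(\pi_V\Pi x)\ge t_0/4$ almost surely.
\end{itemize}
Whenever a trial fails, and $u$ is the prefix of $x$ read so far, start a new trial on $(A_u^TV,\sigma^{|u|}x)$. The conditional law of $\sigma^{|u|}x$ is $\asymp\nu'$. So each trial succeeds with conditional probability at least $c$, and its failure time $n$ has an exponential tail. Hence there is $s>0$ such that, for each trial, the conditional expectation of $e^{sn}{\bf 1}_{\{{\rm failure}\}}$ is at most $1-c/2$. It follows that the starting time $n_*$ of the first successful trial satisfies $\int e^{sn_*}d\nu'\lesssim1$.

For any word $u$ we have $\nu\gtrsim\nu[u]f_u\nu$. Moreover, $\pi_Vf_u$ is $\pi_{A_u^TV}$ followed by an invertible affine contraction. Hence, almost surely,
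$$
g_V(\pi_V\Pi x)\gtrsim\nu[x_{|n_*}]\,t_0\gtrsim c^{\,n_*}.
$$
This gives $\pi_V\nu'\{g_V<t\}\lesssim t^\kappa$. For a Borel set $E$ and $t>0$, we conclude that
$$
\pi_V\nu'(E)\lesssim t^\kappa+\L^k(E\cap\{g_V\ge t\})^{1-1/p}\le t^\kappa+(\pi_V\nu(E)/t)^{1-1/p}.
$$
Optimizing in $t$ proves (ii). \qed

\section{Multifractal analysis}\label{S5}

\subsection{The function $\tau$}
By \eqref{Tj}, $T_j$ is analytic and concave. So $F_j$ is non-increasing on $[0,1]$. There is a Gibbs measure $\nu_{j,q}$ such that
\begin{equation}\label{nujq}
\nu_{j,q}[u]\asymp\mu[u]^q\prod_{i\le j}s_i(u)^{1-\beta_iq}\cdot s_{j+1}(u)^{-T_j(q)} .
\end{equation}
For a Gibbs measure $\nu$, put $H=H(\nu)=-\lim_n\frac1n\int\log\mu[x_{|n}]\,d\nu$. Differentiating \eqref{Tj} and using the variational principle, we get
\begin{equation}\label{TF}
T_j'(q)=\frac{H-\sum_{i\le j}\beta_i\chi_i}{\chi_{j+1}},\qquad F_j(q)=\frac{h-\sum_{i\le j}\chi_i}{\chi_{j+1}},
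\end{equation}
where $H$, $h$ and $\chi_i$ refer to $\nu_{j,q}$.

\begin{lem}\label{lem-tau}
We have $m\le d-1$. The function $\tau$ is well defined and $C^1$ on $[0,1]$, and $\tau'(1)=\dim\mu$. Moreover:
\begin{itemize}
\item[(a)] If $q_{j+1}\le q<q_j$, then $0<F_j(q)\le1$ and
$$\dim\nu_{j,q}=j+F_j(q)=q\tau'(q)-\tau(q).$$
\item[(b)] If $j<m$ and $0\le q<q_{j+1}$, then $\dim\nu_{j,q}>j+1$. As $q\uparrow q_{j+1}$, we have $T_j'(q)-F_j(q)\to\beta_{j+1}-1$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{hsum} and \eqref{TF}, $F_{d-1}\le1$ if this function is ever defined. So $m\le d-1$.

Let $j<m$. At $q=q_{j+1}$ we have $T_j=\beta_{j+1}q-1$. Hence $T_{j+1}=0$ and $\nu_{j+1,q}=\nu_{j,q}$ at this point. So $\tau$ is well defined, and \eqref{TF} gives
\begin{equation}\label{match}
F_{j+1}=(F_j-1)\frac{\chi_{j+1}}{\chi_{j+2}}\ge0,\qquad T'_{j+1}=(T_j'-\beta_{j+1})\frac{\chi_{j+1}}{\chi_{j+2}}\qquad\text{at }q_{j+1}.
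\end{equation}
If $q_{j+1}=1$, then by induction $T_j(1)=0$ and $\beta_1=\dots=\beta_{j+1}=1$.

If $q_{j+1}<1$, we claim that $F_j(q_{j+1})=1$. Either $q_j=1$, or $F_j(q_j)=0$ by induction and \eqref{match}. In both cases $q_{j+1}<q_j$, and the claim follows by continuity. Consequently $T_j'(q_{j+1})=\beta_{j+1}$ and $T'_{j+1}(q_{j+1})=0$. So the one-sided derivatives of $\tau$ agree at $q_{j+1}$.

In both cases $T_j'-F_j=\beta_{j+1}-1$ at $q_{j+1}$. Together with \eqref{TF} and Proposition \ref{pro-dim}, this proves (b).

For (a), the bound $F_j(q)\le1$ comes from the definition of $q_{j+1}$. Next, $F_j(0)=-T_j(0)>0$. This is clear for $j=0$, and for $j\ge1$ it follows from $-T_{j-1}(0)>1$. Since $F_j$ is analytic and non-increasing, and $F_j(q_j)\ge0$, it is positive on $[0,q_j)$. Now (a) follows from \eqref{TF}, Proposition \ref{pro-dim} and \eqref{tau}.

Finally, let $q_{j+1}<q_j=1$. Then $\nu_{j,1}=\mu$ and $0\le F_j(1)\le1$. So $\tau'(1)=j+F_j(1)=\dim\mu$.
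\end{proof}

\subsection{An upper bound for the moment sums}

\begin{pro}\label{pro-upper}
For $q\in[0,1]$ we have $\sum_Q\mu(Q)^q\lesssim r^{\tau(q)}$, where the sum is as in \eqref{Lq}.
\end{pro}

\begin{proof}
For an ordered $\br\in(0,1]^j$, let $M(q,\br)=\sup_\om\sum_J(\pi_j^\om\mu(J))^q$. Here $J$ runs over the grid boxes of positive mass with sides $\br$. For $j=0$, set $M=1$. Changing the sides by bounded factors changes $M$ by a bounded factor. We show by induction on $j\le m$ that, for all ordered $\br\in(0,1]^j$,
\begin{equation}\label{Uj}
M(q,\br)\lesssim\prod_{i\le j}r_i^{\beta_iq-1}\qquad(0\le q\le q_j).
\end{equation}

Assume \eqref{Uj}, and let $q\le q_j$. Let $\br$ be ordered of length greater than $j$, and let $\br'$ consist of its first $j$ entries. Decompose $\mu$ over $\U=\U_{j+1}(r_{j+1})$. By \eqref{box2}, $f_u$ maps the part of $K$ over a box with sides $\br'/u$ into $O(1)$ boxes with sides $\br$. Since $q\le1$, we obtain from \eqref{Uj} and \eqref{nujq}
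\begin{equation}\label{step}
M(q,\br)\lesssim\sum_{u\in\U}\mu[u]^qM(q,\br'/u)\lesssim\prod_{i\le j}r_i^{\beta_iq-1}\cdot r_{j+1}^{T_j(q)}\sum_{u\in\U}\nu_{j,q}[u].
\end{equation}
The last sum equals $1$. If $j<m$, then \eqref{step} at $q=q_{j+1}$ gives \eqref{Uj} for $j+1$ at this value of $q$. H\"older's inequality and the trivial bound at $q=0$ extend it to $[0,q_{j+1}]$. This completes the induction.

The proposition is \eqref{step} with $\br=(r,\dots,r)\in\R^d$.
\end{proof}

\subsection{A lower bound for the mass of boxes}
The next proposition explains the numbers $\beta_i$. It is here that we use Theorem \ref{thm-2}.

\begin{pro}\label{pro-mass}
Let $1\le j\le m$ and $\e>0$, and let $\nu$ be a Gibbs measure with $\dim\nu>j$. Then, for every $\om$ and every ordered $\br\in(0,1]^j$,
$$
\nu\Big\{z:\ \mu(B^\om(z,\br))<r_1^\e\prod_{i\le j}r_i^{\beta_i}\Big\}\lesssim r_1^\kappa .
$$
\end{pro}

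\begin{proof}
We use induction on $j$. It is enough to prove the estimate for small $r_1$, with $O(\e)$ in place of $\e$. The exceptional set is the preimage under $\pi_j^\om$ of a Borel subset of $\R^j$. By Theorem \ref{thm-2}(ii), we may therefore replace $\nu$ by any other Gibbs measure of dimension greater than $j$. Using Lemma \ref{lem-tau}(b), take $\nu=\nu_{j-1,q}$ with $q<q_j$ so close to $q_j$ that
\begin{equation}\label{cost}
\Big|\frac{H-h+\sum_{i<j}(1-\beta_i)\chi_i}{\chi_j}-(\beta_j-1)\Big|<\e .
\end{equation}

Let $\U=\U_j(c_2r_j)$ with $c_2$ small, and let $\br'=(r_1,\dots,r_{j-1})$. Write each $x\in\Sigma$ as $ux'$ with $u\in\U$, and put $z'=\Pi x'$. Let $G$ be the set of those $x$ which satisfy the following conditions.
\begin{itemize}
\item[(a)] $|\log(\mu[u]/\nu[u])+|u|(H-h)|$ and all the numbers $|\log s_i(u)+|u|\chi_i|$ are at most $\e\log(1/r_1)$.
\item[(b)] $\mu\big(B^{\om u}(z',c\,\br'/u)\big)\ge r_1^{2\e}\prod_{i<j}(r_i/s_i(u))^{\beta_i}$.
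\item[(c)] $\nu\big(B^{\om u}(z',C\,\br'/u)\big)\le r_1^{-\e}\prod_{i<j}(r_i/s_i(u))$.
\end{itemize}
We check that $\nu(\Sigma\setminus G)\lesssim r_1^\kappa$. For (a), this follows from the large deviation estimate, since $|u|\lesssim\log(1/r_1)$. Conditions (b) and (c) are automatic if $j=1$. If $j\ge2$, then (H1) gives $s_1(u)\gtrsim s_j(u)^{1-c}$. So $r_1\le r_1/s_1(u)\lesssim r_1^c$, and the induction hypothesis controls (b). For (c), the averages of a probability density over the translates of a fixed box exceed $t$ only on a set of Lebesgue measure at most $1/t$. We combine this with the $L^p$ bound of Theorem \ref{thm-2}(i).

Let $J\subset\R^j$ be a grid box with sides $\br/2$. Put $\widetilde J=(\pi_j^\om\Pi)^{-1}J$, and let $z\in\Pi\widetilde J$. Suppose that $[u]\cap G\cap\widetilde J$ contains a point $ux'$. Then $B^\om(f_uz',\br/2)\subset B^\om(z,\br)$. By \eqref{box1}, \eqref{box2}, (b) and (c),
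\begin{align*}
\mu\big([u]\cap\Pi^{-1}B^\om(z,\br)\big)&\gtrsim\mu[u]\,r_1^{2\e}\prod_{i<j}(r_i/s_i(u))^{\beta_i},\\
\nu\big([u]\cap\widetilde J\big)&\lesssim\nu[u]\,r_1^{-\e}\prod_{i<j}(r_i/s_i(u)).
\end{align*}
By (a), \eqref{cost} and $s_j(u)\asymp r_j$,
$$
\frac{\mu[u]}{\nu[u]}\prod_{i<j}s_i(u)^{1-\beta_i}\gtrsim r_1^{O(\e)}r_j^{\beta_j-1}.
$$
Summing over $u$, we get
$$
\mu(B^\om(z,\br))\gtrsim r_1^{O(\e)}\prod_{i\le j}r_i^{\beta_i-1}\cdot\nu(G\cap\widetilde J).
$$
This is the required bound whenever $\nu(G\cap\widetilde J)\ge r_1^\e\prod_{i\le j}r_i$. The other boxes together carry $\nu$-mass $\lesssim r_1^\e+\nu(\Sigma\setminus G)$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-1}}
Let $0\le q<1$, and choose $j$ with $q_{j+1}\le q<q_j$. Put
$$
\nu=\nu_{j,q},\qquad\alpha=\tau'(q),\qquad f=\alpha q-\tau(q).
$$
By Lemma \ref{lem-tau}(a), $\nu$ is exact dimensional, of dimension $f>j$.

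We first show that
\begin{equation}\label{uld}
\limsup_{r\to0}\frac{\log\mu(B(z,r))}{\log r}\le\alpha\qquad\text{for $\nu$-a.e.\ }z .
\end{equation}
Fix a past $\om$. For $r=2^{-n}$, write $x=ux'$ with $u\in\U_{j+1}(r)$, and let $\br'=(r,\dots,r)\in\R^j$. By \eqref{box2},
$$
\mu(B(\Pi x,Cr))\gtrsim\mu[u]\,\mu\big(B^{\om u}(\Pi x',c\,\br'/u)\big).
$$
If $j=0$, the last factor is $1$. If $j\ge1$, then $r/s_1(u)\lesssim r^c$ by (H1), and we apply Proposition \ref{pro-mass} and the Borel--Cantelli lemma. In both cases, for each $\e>0$, for $\nu$-a.e.\ $x$ and for all large $n$,
$$
\mu(B(\Pi x,Cr))\gtrsim r^\e\mu[u]\prod_{i\le j}(r/s_i(u))^{\beta_i}.
$$
By the ergodic theorem, the left side of \eqref{uld} is therefore at most
$$
\sum_{i\le j}\beta_i+\frac{H-\sum_{i\le j}\beta_i\chi_i}{\chi_{j+1}},
$$
which equals $\alpha$ by \eqref{TF}. This proves \eqref{uld}.

Now fix $\e>0$. By \eqref{uld} and the exact dimensionality of $\nu$, for all small $r$ there are at least $r^{-f+\e}$ grid cubes $Q$ of side $r$ with $\mu(3Q)\ge r^{\alpha+\e}$. Hence $\sum_Q\mu(Q)^q\gtrsim r^{\tau(q)+2\e}$. Together with Proposition \ref{pro-upper}, this shows that the limit in \eqref{Lq} exists and equals $\tau(q)$. The case $q=1$ is trivial. At $q=0$, we see that $K$ has box dimension $-\tau(0)$ and carries a measure of this dimension. So $\dim_HK=-\tau(0)$. With Lemma \ref{lem-tau}, this proves (i).

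For (ii), let $L(\alpha')$ be the set of points of $K$ at which the lower local dimension of $\mu$ is at most $\alpha'$. The usual covering argument gives
\begin{equation}\label{cover}
\dim_HL(\alpha')\le\alpha'q'-\tau(q')\qquad\text{for all }q'\in[0,1],
\end{equation}
whenever $L(\alpha')$ is non-empty. This is the upper bound in (ii).

Let $\alpha'<\alpha$. As $q'\downarrow q$,
$$
\alpha'q'-\tau(q')=f-(\alpha-\alpha')q'+o(q'-q),
$$
which is less than $f$ for $q'$ close to $q$. So $\nu(L(\alpha'))=0$ by \eqref{cover}. Combining this with \eqref{uld}, we get $\nu(E_\mu(\alpha))=1$. Hence
$$
\dim_HE_\mu(\alpha)\ge f\ge\min_{0\le q'\le1}\{\alpha q'-\tau(q')\}.
$$
For $\alpha=\tau'(1)=\dim\mu$, the same conclusion holds with $\nu=\mu$, because $\mu$ is exact dimensional. Since $\tau'$ is continuous, these cases cover every $\alpha\in[\tau'(1),\tau'(0)]$. \qed

\end{document}
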